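\documentclass[leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}

\def\RR{\mathbb{R}}
\def\II{\mathbf{I}}
\def\CH{\mathcal{C}}
\def\SS{\mathcal{S}}
\def\ep{\epsilon}
\def\chiae{\chi_{\mathrm{ae}}}

\begin{document}

\title{Measurable colourings for the price of one dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study colourings of the space $\ell_p^d$, $1<p<\infty$, with forbidden
distances. How fast the number of colours grows with the number $k$ of
distances is a question which originates with P.~Erd\H os. We show that the
growth is exponential for every real $p>1$ and every $d\ge3$: the logarithm
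of the number of colours has order exactly $dk$. We also show that in any
finite colouring some colour realizes all large distances. No measurability
is assumed. Both results follow from a transfer theorem, which turns an
arbitrary colouring of $\ell_p^{d+1}$ into a measurable colouring of almost
all of $\ell_p^d$ avoiding the same distances.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Consider the space $\ell_p^d$, i.e. $\RR^d$ with the norm
$\|x\|=(|x_1|^p+\dots+|x_d|^p)^{1/p}$, where $1<p<\infty$, and a set
$D\subset(0,\infty)$. A subset of a normed space $Z$ \textbf{avoids} $D$ if
no distance between two of its points belongs to $D$. The \textbf{chromatic
number} $\chi(Z,D)$ is the least number of sets avoiding $D$ which cover $Z$.
For $D=\{1\}$ its determination is the Hadwiger--Nelson problem. Our concern
is with \textbf{lower bounds valid for arbitrary colourings}.

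Measurable colourings are much better understood, because Fourier analysis
applies to them.

\begin{theorem}[Kolountzakis \cite{Kol}, Bukh \cite{Bukh}]\label{th:known}
Let $d\ge2$. A measurable subset of $\ell_p^d$ of positive upper density
realizes all sufficiently large distances. For every $k$ there are $k$
distances such that any measurable set avoiding them has upper density
exponentially small in $k$.
\end{theorem}

For the Euclidean plane the first statement is due to Furstenberg,
Katznelson and Weiss \cite{FKW}.

\medskip\noindent
{\it Remark.} Non-measurable colourings can be very efficient. Alon,
Buci\'c and Sauermann \cite{ABS} used $\mathbb Q$-linear functionals to
prove that $\chi(Z,\{1\})\le2^d$ for a Baire typical norm on $\RR^d$. To
defeat colourings of this kind one needs many linear relations over
$\mathbb Q$ between vectors of forbidden lengths. When $p$ is irrational,
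the sphere of $\ell_p^d$ is not algebraic and has only finitely many
symmetries, so there is no evident source of such relations.

\begin{notation}
Let $\chi_k(Z)$ be the maximum of $\chi(Z,D)$ over all sets $D$ of at most
$k$ distances.
\end{notation}

A product of colourings gives $\chi_k\le\chi_1^k$. Erd\H os \cite{Er} asked
whether $\chi_k$ of the Euclidean plane grows polynomially or exponentially.
The same quantity was later studied in higher dimensions and for the
$\ell_p$ norms, see \cite{Kup,Nas}. The lower bounds of these papers are
polynomial in $k$ when the dimension is fixed.

\begin{problem}\label{pr}
Is the growth of $\chi_k(\ell_p^d)$ in $k$ polynomial or exponential? Can
$\chi(\ell_p^d,D)$ be finite for an unbounded set $D$?
\end{problem}

We answer both questions in all dimensions $d\ge3$. The plane is not covered
by our method.

\begin{theorem}\label{th:main}
Let $1<p<\infty$ and $d\ge3$.
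\begin{itemize}
\item[a)] For every $k\ge 1$ one has
$$3^k\le\chi_k(\ell_p^d)\le 11^{dk}.$$
If $d$ exceeds an absolute constant, then also
$\chi_k(\ell_p^d)\ge1.2^{(d-1)k}$. Thus $\log\chi_k(\ell_p^d)$ lies between
two positive absolute multiples of $dk$.
\item[b)] In any partition of $\ell_p^d$ into finitely many sets, one of the
sets realizes all sufficiently large distances. In particular,
$\chi(\ell_p^d,D)$ is infinite for every unbounded $D$.
\end{itemize}
\end{theorem}

\noindent
{\it Remark.} Part b) is false for $p=1$ and $p=\infty$. These norms are
maxima of finitely many linear forms, and colouring a point by the parities
of the integer parts of these forms avoids all odd distances.

\subsection{The transfer theorem}

Theorem \ref{th:main} comes from a general comparison between arbitrary and
measurable colourings. Let $Y\ne\{0\}$ be any finite-dimensional normed
space. Define $Z=Y\times\RR$ and $Z^+=Y\times\RR^2$ with the norms
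$$
\|(y,z)\|^p=\|y\|^p+|z|^p,\qquad
\|(y,z_1,z_2)\|^p=\|y\|^p+|z_1|^p+|z_2|^p .
$$

\begin{theorem}\label{th:transfer}
Let $1<p<\infty$. Suppose that $Z^+$ is partitioned into arbitrary sets
$C_1,\dots,C_l$, and that $C_i$ avoids $D_i\subset(0,\infty)$. Then there
are Lebesgue measurable sets $A_1,\dots,A_l$ covering $Z$ up to a null set
such that $A_i$ avoids $D_i$.
\end{theorem}

Let $\chiae(Z,D)$ be the least number of measurable sets avoiding $D$ which
cover almost all of $Z$. Every finite set has a translate missing a given
null set. Hence the de Bruijn--Erd\H os compactness theorem gives
$\chi\le\chiae$, and Theorem \ref{th:transfer} shows that the two sequences
interlace. (We do not distinguish between infinite values.)

\begin{corollary}\label{cor}
For $1<p<\infty$, $d\ge2$ and any $D\subset(0,\infty)$,
$$\chi(\ell_p^d,D)\le\chiae(\ell_p^d,D)\le\chi(\ell_p^{d+1},D).$$
\end{corollary}

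So any lower bound for measurable colourings of $\ell_p^d$, including the
case of a single distance, holds for all colourings of $\ell_p^{d+1}$.

\medskip\noindent
{\it Remark.} The extra dimension is used as follows. Average a character of
$\RR^2$, possibly discontinuous, over the arc $z_1^p+z_2^p=z^p$. The result
is a superposition of characters in $z$, because the arcs are dilates of one
another. Multiplied by $z^p$, it is also a superposition of characters in
$z^p$, because it is a convolution. Since $z\mapsto z^p$ is not linear, the
two properties force the average to be continuous, up to an error which is
small for most radii.

\subsubsection*{Existing literature}
Measurable chromatic numbers were studied by Falconer \cite{Fal} and
Sz\'ekely \cite{Sz}, who discussed their relation to the ordinary ones. For
the Euclidean plane, Davies \cite{Dav} proved that no finite colouring
avoids the odd distances, and Davies, McCarty and Pilipczuk \cite{DMP}
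treated prime and polynomial distances. These proofs rely on the arithmetic
of a quadratic form. Algebraic tools are available more generally when $p$
is rational, and we make no claim of priority for such special exponents.
For irrational $p$ we know of no earlier superpolynomial lower bound for
$\chi_k(\ell_p^d)$, and of no earlier transfer theorem.

We borrow the invariant integral of Agnew and Morse \cite{AM} and a
decomposition of de Leeuw and Glicksberg \cite{LG}. Dilating an exponential
sum and then taking a moment is a device of Mordell \cite{Mor}. Lemma
\ref{lm:bukh} is one half of Bukh's product theorem \cite{Bukh}; we include
a proof of the form that we need.

All results are proved in \S\ref{sec:proofs}. Questions which remain are
collected in \S\ref{sec:rems}. In \S\ref{sec:app} we prove the two classical
lemmas for completeness.

\section{Proofs}\label{sec:proofs}

We first fix the tools from harmonic analysis. Then we prove the continuity
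statement described in the last remark, and deduce the two theorems.

\subsection{Discontinuous characters}

For a finite-dimensional real vector space $V$, let $\widehat V$ be the
compact group of \emph{all} characters of $V$, continuous or not. By
Bochner's theorem for discrete groups, every positive definite function on
$V$ has the form
$$\hat\rho(v)=\int_{\widehat V}\zeta(v)\,d\rho(\zeta)$$
for a unique finite positive Radon measure $\rho$, its \textbf{spectral
measure}. The continuous characters of $\RR$ form a $\sigma$-compact, hence
Borel, subgroup $\CH\subset\widehat\RR$.

\begin{lemma}[Agnew--Morse]\label{lm:AM}
On the space of all bounded functions on $\RR$ with bounded support there is
a positive linear functional $\II$ which extends the Riemann integral and
satisfies
$$\II_s\,F(as+b)=|a|^{-1}\,\II_s\,F(s)\qquad(a\ne0,\ b\in\RR).$$
\end{lemma}

The subscript names the variable of integration. We fix $\II$ once and for
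all. Call $E\subset\RR$ \textbf{negligible} if $\II(1_{E\cap J})=0$ for
every bounded interval $J$. Subsets, finite unions and affine images of
negligible sets are negligible. An interval of positive length is not.

\begin{lemma}[de Leeuw--Glicksberg]\label{lm:LG}
Let $T$ be a unitary representation of $V$, not necessarily continuous. Let
$P$ be the orthogonal projection onto the closed invariant subspace of those
vectors $g$ for which $v\mapsto T_vg$ is continuous. Then for every vector
$f$ and every $\eta>0$, the vector $Pf$ lies in the closed convex hull of
$\{T_vf:\|v\|<\eta\}$.
\end{lemma}

The functional $\II$ is only finitely additive, so it cannot be interchanged
with an integral. The following estimate serves as a substitute.

\begin{lemma}\label{lm:zero}
If $\rho$ is a complex Radon measure on $\widehat\RR$, and $w$ is Riemann
integrable with bounded support, then
$$|\II(w\hat\rho)|\le\|w\|_{L^1}\,|\rho|(\CH).$$
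\end{lemma}

\begin{proof}
The part of $\rho$ on $\CH$ satisfies the estimate trivially, so assume that
$|\rho|(\CH)=0$. Let $t\in\RR$ act on $L^2(|\rho|)$ by multiplication by
$\zeta(t)$. If $g$ has a continuous orbit, then the transform of
$|g|^2|\rho|$ is continuous. By the usual Bochner theorem and uniqueness,
this measure is carried by $\CH$, so $g=0$.

Apply Lemma \ref{lm:LG} to the constant function $1$. For any $\ep,\eta>0$
it gives a convex combination $\sum a_j\zeta(t_j)$, with $|t_j|<\eta$, whose
norm in $L^1(|\rho|)$ is less than $\ep$. Then
$|\sum a_j\hat\rho(h+t_j)|<\ep$ for all $h$. By translation invariance,
$$
|\II(w\hat\rho)|=\Big|\sum_j a_j\II_h\big[w(h+t_j)\hat\rho(h+t_j)\big]\Big|
\le\ep\|w\|_{L^1}+\|\rho\|\sup_{|t|<\eta}\|w(\cdot+t)-w\|_{L^1}.
$$
Let $\ep$ and $\eta$ tend to $0$.
\end{proof}

\subsection{Functions with two additive structures}

In this subsection $\sigma$ is a positive measure of mass at most $1$ on some
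space, and $\|\cdot\|_1$ is the norm of $L^1(\sigma)$. A function
$N:\RR\to L^\infty(\sigma)$ is \textbf{positive definite} if each finite sum
$\sum c_j\bar c_{j'}N(h_j-h_{j'})$ is nonnegative $\sigma$-almost
everywhere. In this case $|N(h)|\le N(0)$.

\begin{proposition}\label{pr:key}
Let $1<p<\infty$, and let $R:\RR\to L^\infty(\sigma)$ be positive definite
with $R(0)=1$. Suppose that for every $b>0$ there is a complex linear
combination $N$ of positive definite functions such that
\begin{equation}\label{eq:two}
hR(h^{1/p})=N(h)\qquad(0<h<b).
\end{equation}
Then there is a continuous map $\Psi:(0,\infty)\to L^1(\sigma)$ such that
the set
$$\{h>0:\ \|R(h^{1/p})-\Psi(h)\|_1>\ep\}$$
is negligible for every $\ep>0$.
\end{proposition}

The proof occupies the rest of the subsection. Fix $b$ and the corresponding
$N$.

\subsubsection{Splitting off the continuous part}

Assume first that $N$ itself is positive definite. For
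$0\le g\in L^1(\sigma)$ let $\rho_g$ be the spectral measure of the scalar
function $h\mapsto\int N(h)g\,d\sigma$. By uniqueness, $g\mapsto\rho_g$
extends to a bounded positive linear map on $L^1(\sigma)$. Since
$L^\infty=(L^1)^*$, the formulas
$$
\int N^c(h)g\,d\sigma=\int_{\CH}\zeta(h)\,d\rho_g,\qquad
\int W(h)g\,d\sigma=\int_{\widehat\RR\setminus\CH}\zeta(h)\,d\rho_g
$$
define positive definite functions with $N=N^c+W$. Testing against
$|g|\le1$ we get
$$
\|N^c(h)-N^c(h')\|_1\le2\int_\CH|\zeta(h-h')-1|\,d\rho_1 .
$$
By dominated convergence, $N^c$ is uniformly continuous in $L^1(\sigma)$.

For general $N$, split each term of the linear combination in this way. We
obtain $N=N^c+W$, with both parts bounded in $L^\infty(\sigma)$, and with
the following properties.
\begin{enumerate}
\item $N^c$ is uniformly continuous in $L^1(\sigma)$.
\item For $g\in L^1(\sigma)$, the function $h\mapsto\int W(h)g\,d\sigma$ is
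the transform of a complex measure carried by $\widehat\RR\setminus\CH$.
\item There is a complex Radon measure $\rho$ on $\widehat{\RR^4}$ with
$$
\hat\rho(h_1,h_2,h_3,h_4)=\int W(h_1)W(h_2)\overline{W(h_3)W(h_4)}\,d\sigma,
$$
and $t\mapsto\zeta(t,0,0,0)$ is discontinuous for $|\rho|$-almost every
$\zeta$.
\end{enumerate}
To check (3), expand the product. Each term is a multiple of
$\int W_1(h_1)W_2(h_2)\overline{W_3(h_3)W_4(h_4)}\,d\sigma$, where the $W_j$
are positive definite pieces of $W$. By the Schur product theorem this
function is positive definite on $\RR^4$. The first marginal of its spectral
measure is the spectral measure of $h\mapsto\int W_1(h)g\,d\sigma$, with
$g=W_2(0)W_3(0)W_4(0)$. This marginal gives no mass to $\CH$.

We shall prove that
$$Q=\II_h\Big[1_{(0,b)}(h)\int|W(h)|^2\,d\sigma\Big]$$
vanishes. By (1), on $(0,b)$ the function $N^c$ is a uniform limit in
$L^1(\sigma)$ of step functions. Applying (2) and Lemma \ref{lm:zero} on each
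step, we get $\II_h[1_{(0,b)}\int N^c\overline W\,d\sigma]=0$. Therefore
\begin{equation}\label{eq:Q}
Q=\II_h\Big[1_{(0,b)}(h)\int hR(h^{1/p})\overline{W(h)}\,d\sigma\Big].
\end{equation}

\subsubsection{Dilations and the fourth moment}

Take a positive integer $n$ and put $\lambda_j=1+j/n$ for $j=1,\dots,n$.
Replace $h$ by $\lambda_j^ph$ in (\ref{eq:Q}), and average over $j$. This
gives
\begin{equation}\label{eq:Q2}
Q=\II_h\Big[1_{(0,b)}(h)\int\frac1n\sum_{j=1}^n
R(\lambda_jh^{1/p})\,\overline{B_j(h)}\,d\sigma\Big],
\end{equation}
where
$$
B_j(h)=w_j(h)W(\lambda_j^ph),\qquad
w_j(h)=\lambda_j^{2p}\,h\,1_{(0,b)}(\lambda_j^ph).
$$
The weights are Riemann integrable, and $0\le w_j\le4^pb\,1_{(0,b)}$.

Fix $h$. At $\sigma$-almost every point, the sequence
$m\mapsto R(mh^{1/p}/n)$ is positive definite on $\mathbb Z$ and equals $1$
at $m=0$. By Herglotz's theorem it is an average of the sequences $e^{imt}$.
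Since $\lambda_j=(n+j)/n$, we have almost everywhere
$$
\Big|\sum_jR(\lambda_jh^{1/p})\overline{B_j}\Big|\le\max_t|B(t)|,
\qquad B(t)=\sum_jB_je^{ijt}.
$$
The polynomial $B^2$ has fewer than $2n$ terms. The Cauchy--Schwarz
inequality for its coefficients gives
$$
\max_t|B(t)|^4\le2n\sum_{J}B_{j_1}B_{j_2}\overline{B_{j_3}B_{j_4}},
$$
where $J=(j_1,j_2,j_3,j_4)$ runs over the solutions of $j_1+j_2=j_3+j_4$ in
$\{1,\dots,n\}$. There are at most $n^3$ of them.

H\"older's inequality holds for every positive linear functional. Applying
it to (\ref{eq:Q2}) we obtain
$$
Q^4\le\frac{2b^3}{n^3}\sum_J
\II_h\big[(w_{j_1}w_{j_2}w_{j_3}w_{j_4})(h)\,\hat\rho(h\mu_J)\big],\qquad
\mu_J=(\lambda_{j_1}^p,\lambda_{j_2}^p,\lambda_{j_3}^p,\lambda_{j_4}^p).
$$
For $\zeta\in\widehat{\RR^4}$ consider the linear subspace
$$L(\zeta)=\{\mu\in\RR^4:\ t\mapsto\zeta(t\mu)\text{ is continuous}\}.$$
The function $h\mapsto\hat\rho(h\mu_J)$ is the transform of the image of
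$\rho$ under the restriction of characters to the line $\RR\mu_J$. Hence
Lemma \ref{lm:zero} yields
\begin{equation}\label{eq:count}
Q^4\le C\int\frac{\#\{J:\ \mu_J\in L(\zeta)\}}{n^3}\,d|\rho|(\zeta),
\end{equation}
where $C$ depends only on $b$ and $p$. Note that $\rho$ does not depend
on~$n$.

\subsubsection{Final count}

By (3), for almost every $\zeta$ the subspace $L(\zeta)$ lies in a
hyperplane $a_1\mu_1+\dots+a_4\mu_4=0$. If $\mu_J\in L(\zeta)$, then
$(\lambda_{j_1},\lambda_{j_2},\lambda_{j_3})$ is a zero of
$$
\phi(x_1,x_2,x_3)=a_1x_1^p+a_2x_2^p+a_3x_3^p+a_4(x_1+x_2-x_3)^p .
$$
This function is analytic on the convex domain where all four bases are
positive. It is not identically zero. Indeed,
$$\partial_1\partial_2\phi=a_4\,p(p-1)(x_1+x_2-x_3)^{p-2},$$
so $\phi\equiv0$ would imply $a_4=0$, and then $a_1=a_2=a_3=0$.

Thus the zeros of $\phi$ with all four bases in $[1,2]$ form a compact set
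of measure zero. Such a set contains $o(n^3)$ points of the grid
$\frac1n\mathbb Z^3$. So the integrand in (\ref{eq:count}), which is at most
$1$, tends to $0$ almost everywhere as $n\to\infty$. We conclude that $Q=0$.

It follows that $\{h\in(0,b):\|W(h)\|_1>\ep\}$ is negligible for every
$\ep>0$. Put $\Psi(h)=N^c(h)/h$ on $(0,b)$. For each $\eta>0$, the set of
$h\in(0,b)$ with $\|R(h^{1/p})-\Psi(h)\|_1>\ep$ is contained in
$$(0,\eta)\cup\{h\in(0,b):\|W(h)\|_1>\ep\eta\}.$$
Hence it is negligible. The maps $\Psi$ obtained from two values of $b$ agree
on their common domain, since they are continuous and negligible sets have
dense complements. Proposition \ref{pr:key} is proved. \qed

\subsection{Proof of Theorem \ref{th:transfer}}

We replace the given colouring by a translation invariant random one, and
restrict it to a random copy of $Z$ in $Z^+$. Proposition \ref{pr:key} then
produces a random colouring in which distances \emph{close} to a forbidden
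one are rarely monochromatic. Such a colouring can be smoothed.

\subsubsection{Stationary colourings}

\begin{definition}
A \textbf{stationary colouring} of $V$ is a translation invariant Radon
probability measure on the compact space of all maps
$c:V\to\{1,\dots,l\}$. Its \textbf{correlations} are
$$K_i(v)=\operatorname{Prob}\big(c(0)=c(v)=i\big),\qquad i=1,\dots,l.$$
The set of all tuples $(K_1,\dots,K_l)$ which arise in this way is denoted
by $\SS(V)$.
\end{definition}

Correlations are nonnegative and positive definite. The set $\SS(V)$ is
convex, and it is compact for pointwise convergence. Composition with a
linear map $V'\to V$ sends $\SS(V)$ to $\SS(V')$.

The colourings of $Z^+$ in which each colour $i$ avoids $D_i$ form a
nonempty compact translation invariant set. By the Markov--Kakutani theorem
it carries a stationary colouring. So there is $K^+\in\SS(Z^+)$ with
$K_i^+(v)=0$ whenever $\|v\|\in D_i$.

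\subsubsection{Averaging over an arc}

For $0<s<1$ the map
$$\iota_s(y,z)=\big(y,\ s^{1/p}z,\ (1-s)^{1/p}z\big)$$
is a linear isometric embedding of $Z$ in $Z^+$. Put
$$K_i(v)=\II_s\big[1_{(0,1)}(s)\,K^+_i(\iota_sv)\big].$$
By the separation theorem, $K$ lies in the closed convex hull of the tuples
$K^+\circ\iota_s$. Hence $K\in\SS(Z)$, and
\begin{equation}\label{eq:van}
K_i(v)=0\quad\text{if }\|v\|\in D_i.
\end{equation}

Let $\sigma_i$ be the spectral measure of $K_i^+$, and let $\xi$ denote the
variable character of $Z^+$. For a bounded family
$F(s)\in L^\infty(\sigma_i)$ vanishing for large $|s|$, define
$\II_sF(s)\in L^\infty(\sigma_i)$ as the functional
$g\mapsto\II_s\int F(s)g\,d\sigma_i$ on $L^1(\sigma_i)$. This operation is
linear and positive, and it has the same invariance as $\II$. Set
$$R_i(z)=\II_s\big[1_{(0,1)}(s)\,\xi(\iota_s(0,z))\big].$$
Then $K_i(y,z)=\int\xi(y,0,0)R_i(z)\,d\sigma_i$. Consequently
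\begin{equation}\label{eq:lip}
|K_i(y,z)-K_i(y,z')|\le\|R_i(z)-R_i(z')\|_1\quad\text{for all }y\in Y.
\end{equation}

\begin{lemma}
The function $R_i$ satisfies the assumptions of Proposition \ref{pr:key}.
\end{lemma}

\begin{proof}
For each $s$ and $\xi$, the map $z\mapsto\xi(\iota_s(0,z))$ is a character.
So $R_i$ is positive definite and $R_i(0)=1$. Given $b>0$, put
$$
F(s)=1_{(0,b)}(s)\,\xi(0,|s|^{1/p},0),\qquad
G(s)=1_{(-b,0)}(s)\,\overline{\xi(0,0,|s|^{1/p})}.
$$
For $0<h<b$ we have
$$
\II_s\big[F(s)\overline{G(s-h)}\big]
=\II_s\big[1_{(0,h)}(s)\,\xi(0,s^{1/p},(h-s)^{1/p})\big]=hR_i(h^{1/p}),
$$
where the last step replaces $s$ by $hs$. By polarization, the left-hand
side is a linear combination of four functions of the form
$N_H(h)=\II_s[H(s)\overline{H(s-h)}]$. Each of them is positive definite,
since $N_H(h-h')=\II_s[H(s+h)\overline{H(s+h')}]$.
\end{proof}

Let $\Psi_i$ be the continuous map which Proposition \ref{pr:key} assigns
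to $R_i$.

\subsubsection{Thickening the forbidden spheres}

\begin{lemma}\label{lm:thick}
There is $K^*\in\SS(Z)$ such that
\begin{equation}\label{eq:thick}
K_i^*(y,z)\le\big\|\Psi_i(z^p)-\Psi_i(r^p-\|y\|^p)\big\|_1
\end{equation}
whenever $1\le i\le l$, $r\in D_i$, $0<\|y\|<r$ and $z>0$.
\end{lemma}

\begin{proof}
By compactness of $\SS(Z)$, it suffices to satisfy finitely many of these
inequalities with an error $3\ep$, for arbitrary $\ep>0$. We look for $K^*$
of the form $K^*(v)=K(t^{1/p}v)$, with $t$ close to $1$. For each of the
finitely many quadruples $(i,r,y,z)$ put
$$h=tz^p,\qquad h'=r^p-t\|y\|^p .$$
For $t$ close to $1$ both numbers are positive. The point
$(t^{1/p}y,h'^{1/p})$ has norm $r$. By (\ref{eq:van}) and (\ref{eq:lip}),
$$K_i(t^{1/p}y,t^{1/p}z)\le\|R_i(h^{1/p})-R_i(h'^{1/p})\|_1 .$$
Both $h$ and $h'$ are nonconstant affine functions of $t$. So for $t$ outside
a negligible set, the right-hand side is at most
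$\|\Psi_i(h)-\Psi_i(h')\|_1+2\ep$ for all the quadruples at once. Such $t$
exist arbitrarily close to $1$, and the $\Psi_i$ are continuous.
\end{proof}

\subsubsection{Completing the proof}

Let $\Omega$ be the probability space of a stationary colouring with
correlations $K^*$. Let $T$ be the representation of $Z$ on $L^2(\Omega)$ by
translations, and let $e_i$ be the indicator of the event $c(0)=i$. Thus
$K_i^*(v)=\langle T_ve_i,e_i\rangle$. Put $f_i=Pe_i$, with $P$ as in Lemma
\ref{lm:LG}. By that lemma $f_i\ge0$, and by linearity $\sum f_i=1$. Since
$P$ commutes with $T$, the same lemma gives, for every $\eta>0$,
$$
0\le\langle T_uf_i,f_i\rangle=\langle T_uPe_i,e_i\rangle
\le\sup_{\|v\|<\eta}K_i^*(u+v).
$$
Let $U_i=\{u\in Z:\|u\|\in D_i\}$. If $u=(y,z)\in U_i$, $y\ne0$ and $z>0$,
then the right-hand side tends to $0$ with $\eta$, by (\ref{eq:thick}) and
the continuity of $\Psi_i$. Such points and their negatives are dense in
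$U_i$. The function $u\mapsto\langle T_uf_i,f_i\rangle$ is even and
continuous. Hence
\begin{equation}\label{eq:orth}
\langle T_uf_i,f_i\rangle=0\quad\text{for all }u\in U_i.
\end{equation}

Being continuous, the map $v\mapsto T_vf_i\in L^2(\Omega)$ has a jointly
measurable version $F_i(v,\omega)$. Choose a countable dense subset $U_i'$
of $U_i$. By (\ref{eq:orth}) and Fubini's theorem, there is an $\omega$ such
that for almost all $v$
$$
F_i(v,\omega)\ge0,\qquad\sum_iF_i(v,\omega)=1,\qquad
F_i(v,\omega)F_i(v+u,\omega)=0\quad(u\in U_i').
$$
The measurable sets $E_i=\{v:F_i(v,\omega)>0\}$ cover almost all of $Z$. The
set $E_i\cap(E_i-u)$ is null for $u\in U_i'$. Translation is continuous in
$L^1_{\rm loc}$, so it is null for all $u\in U_i$.

Let $A_i$ be the set of Lebesgue density points of $E_i$. It differs from
$E_i$ by a null set. If $v$ and $v+u$ both belong to $A_i$, then $v$ is a
density point of $E_i\cap(E_i-u)$, and so $u\notin U_i$. Thus $A_i$ avoids
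$D_i$. \qed

\subsection{Proof of Theorem \ref{th:main}}

Put $n=d-1\ge2$, so that Theorem \ref{th:transfer} applies with
$Z=\ell_p^n$ and $Z^+=\ell_p^d$. Write $|A|$ for Lebesgue measure. Let
$\delta_L(D)$ be the supremum of $|A|/L^n$ over all measurable sets
$A\subset[0,L]^n$ avoiding $D$. Covering a large cube by cubes of side $L$,
one sees that
$$\delta(D):=\inf_L\delta_L(D)=\lim_{L\to\infty}\delta_L(D).$$
Clearly $\chiae(\ell_p^n,D)\ge1/\delta(D)$.

\subsubsection{Adding a large distance}

\begin{lemma}[cf. \cite{Bukh}]\label{lm:bukh}
For any $D$ one has
$\limsup_{r\to\infty}\delta(D\cup\{r\})\le\delta(D)\,\delta(\{1\})$.
\end{lemma}

\begin{proof}
Away from the coordinate hyperplanes, the unit sphere is smooth and has
positive Gaussian curvature. By stationary phase, a smooth compactly
supported density on this part has a Fourier transform tending to $0$ at
infinity \cite[Ch.~VIII, \S3]{St}. Summing a series of such densities, we
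get a finite even positive measure $\nu$ whose support is the unit sphere
and whose Fourier transform $\mathcal F\nu$ tends to $0$.

Let $r_j\to\infty$ realize the upper limit, and fix $L$. By rescaling, there
are measurable sets $A_j\subset[0,L]^n$ avoiding $\{1\}\cup r_j^{-1}D$ with
$$|A_j|\ge L^n\big(\delta(D\cup\{r_j\})-1/j\big).$$
Pass to a subsequence along which $1_{A_j}\to g$ weakly in $L^2$. The
density of $A_j$ in any axis-parallel cube of side $q$ is at most
$\delta_{r_jq}(D)$. Hence $0\le g\le\delta(D)$ almost everywhere.

The transforms $\mathcal F1_{A_j}$ converge to $\mathcal Fg$ pointwise, and
they are bounded both uniformly and in $L^2$. Since $\mathcal F\nu\to0$,
Plancherel's theorem gives
$$
\iint g(x)g(x+u)\,dx\,d\nu(u)
=\lim_j\int|\mathcal F1_{A_j}|^2\,\mathcal F\nu
=\lim_j\int|A_j\cap(A_j-u)|\,d\nu(u)=0 .
$$
The inner integral on the left is continuous and nonnegative, so it vanishes
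for every unit vector $u$. As above, the density points of $\{g>0\}$ then
form a set avoiding the distance $1$. Therefore
$$\lim_j|A_j|=\int g\le\delta(D)\,\delta_L(\{1\})\,L^n.$$
Divide by $L^n$ and let $L\to\infty$.
\end{proof}

By induction on $k$, for every $\ep>0$ any unbounded set of distances
contains a $k$-element subset $D$ with
\begin{equation}\label{eq:dens}
\delta(D)\le\delta(\{1\})^k+\ep .
\end{equation}

\subsubsection{One distance}

Suppose that every subset of a finite set $G\subset\ell_p^n$ avoiding the
distance $1$ contains at most a fraction $\alpha$ of $G$. Averaging over the
translates of $G$ gives $\delta(\{1\})\le\alpha$. Every normed plane contains
an equilateral triangle, so
\begin{equation}\label{eq:third}
\delta(\{1\})\le1/3.
\end{equation}

For all large $n$, Frankl and Wilson \cite{FW} constructed a set
$G\subset\{0,1\}^n$ and a positive integer $w$ such that any subset of $G$
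with no two points at Hamming distance $w$ contains at most a fraction
$1.2^{-n}$ of $G$. On $\{0,1\}^n$ the Hamming distance is the $p$-th power
of the $\ell_p$ distance. After rescaling, we get
\begin{equation}\label{eq:FW}
\delta(\{1\})\le1.2^{-n}
\end{equation}
for all $p$ and all $n$ exceeding an absolute constant.

\subsubsection{Proof of part a)}

Corollary \ref{cor} and (\ref{eq:dens}) give
$\chi_k(\ell_p^d)\ge\delta(\{1\})^{-k}$. Both lower bounds now follow from
(\ref{eq:third}) and (\ref{eq:FW}).

The upper bound is standard. Take a maximal set of centres in $\ell_p^d$
with mutual distances at least $1/3$. Assign each point to a centre at
distance less than $1/3$. Two points at distance $1$ have different centres,
less than $5/3$ apart. By comparing volumes, at most $11^d$ centres lie
within $5/3$ of a given centre, itself included. A greedy colouring of the
centres gives $\chi_1\le11^d$, and so $\chi_k\le11^{dk}$.

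\subsubsection{Proof of part b)}

Suppose that each set $C_i$ of a finite partition of $\ell_p^d$ avoids an
unbounded set $D_i$. By (\ref{eq:dens}) and (\ref{eq:third}),
$\delta(D_i)=0$ for every $i$. On the other hand, the sets $A_i$ of Theorem
\ref{th:transfer} cover almost all of $\ell_p^n$, so $\sum_i\delta(D_i)\ge1$.
This contradiction completes the proof. \qed

\section{Remarks and problems}\label{sec:rems}

{\it Remark 1.} Problem \ref{pr} is not settled here for $d=2$, the
dimension in which Erd\H os posed his question. The assumption $Y\ne\{0\}$
is used in Lemma \ref{lm:thick}: it lets the radius $h'^{1/p}$ vary, and so
escape the negligible set. In the plane one would need the conclusion of
Proposition \ref{pr:key} at a prescribed radius.

\medskip
{\it Remark 2.} Is the extra dimension in Corollary \ref{cor} necessary?
That is, can $\chi(\ell_p^d,D)$ be strictly smaller than
$\chiae(\ell_p^d,D)$ for an irrational $p$ and $d\ge2$?

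\medskip
{\it Remark 3.} The sets $A_i$ avoid the forbidden distances exactly, but
they leave a null set uncoloured. This is harmless for transferring lower
bounds. We do not know whether $\chi(\ell_p^{d+1},D)$ colours always suffice
for a measurable colouring of the whole of $\ell_p^d$.

\medskip
{\it Remark 4.} By compactness, the lower bounds of Theorem \ref{th:main}
are witnessed by finite sets of points. Our proof does not estimate their
size. It would be interesting to have explicit examples.

\section{Appendix: two classical lemmas}\label{sec:app}

\begin{proof}[Proof of Lemma \ref{lm:AM}]
Consider the linear functionals, on bounded real functions with bounded
support, which are dominated by the upper Riemann integral. They are
positive and extend the Riemann integral. They form a convex set, compact for
pointwise convergence, and nonempty by the Hahn--Banach theorem. The affine
group acts on this set: $s\mapsto as+b$ sends $\II$ to the functional
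$F\mapsto|a|\,\II_sF(as+b)$. By the Markov--Kakutani theorem, the functionals
fixed by all translations form a nonempty compact convex set. The dilations
preserve it and commute with each other, so they have a common fixed point
in it. Extend this functional to complex functions by linearity.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lm:LG}]
Let $H_\eta(f)$ be the closed convex hull of $\{T_vf:\|v\|<\eta\}$, and let
$H(f)=\bigcap_\eta H_\eta(f)$. This closed convex set contains $f$. Let $g$
be its unique element of least norm. Since $H_\eta(g)\subset H_{2\eta}(f)$,
we have $H(g)\subset H(f)$. All elements of $H(g)$ have norm at most
$\|g\|$, so $H(g)=\{g\}$.

Every weak cluster point of $T_vg$ as $v\to0$ lies in $H(g)$. Hence
$T_vg\to g$ weakly, and then in norm because $T_v$ is unitary. Thus $Pg=g$.
Finally, $Pg\in H(Pf)=\{Pf\}$, so $Pf=g\in H(f)$.
\end{proof}

\end{document}
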